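\documentclass[11pt,letterpaper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Ot}{\widetilde O}
\newcommand{\lab}{\operatorname{lab}}
\newcommand{\gen}{\operatorname{gen}}
\title{Decremental Biconnectivity in $\log^{o(1)}n$ Amortized Time\\ Without $r$-divisions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We give a randomized data structure for biconnectivity under edge deletions in an arbitrary graph with $n$ vertices and $m$ edges. Preprocessing and all deletions together take expected time
$(m+n)\,2^{O(\sqrt{\log\log n\,\log\log\log n})}=(m+n)\log^{o(1)}n$.
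Queries take $\log^{o(1)}n$ worst-case time and are correct with high probability. The best earlier bound for general graphs was $O(\log^2n\,(\log\log n)^2)$ per edge.

Our bounds also hold for $2$-edge connectivity and connectivity. In general graphs, the decremental version of each of the three problems is therefore strictly easier than the fully dynamic version.
\end{abstract}

\section{Introduction}

A \emph{decremental} graph algorithm answers queries about a graph that loses edges over time. The queries we study ask whether two vertices are \emph{biconnected}: whether they stay connected when any one edge, or any one other vertex, fails.

If insertions are allowed as well, then already connectivity needs $\Omega(\log n)$ time per operation, even with amortization and randomization~\cite{PD}. {\L}\k{a}cki and Sankowski~\cite{LS} obtained constant amortized time for decremental connectivity in planar graphs, and conjectured that deletions can be handled in $o(\log n)$ amortized time in every graph. Holm and Rotenberg~\cite{HR} obtained constant amortized time for biconnectivity in graphs with good $r$-divisions, such as minor-free graphs. They asked whether constant time is possible in general graphs, or whether there is a non-trivial lower bound.

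An $r$-division cuts a graph into small regions with few shared vertices, and an expander has no such division. For sparse general graphs, the best published decremental bounds come from running a fully dynamic algorithm. We go below the fully dynamic lower bound, and below every fixed power of $\log n$, for all graphs. See Table~\ref{tab}.

\begin{table}[h]
\centering\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|c|c|c|}\hline
 & minor-free & \multicolumn{2}{c|}{general graphs}\\
 & \emph{previous} & \multicolumn{1}{c}{\emph{previous}} & \textbf{here}\\\hline
connectivity & $O(1)$ \cite{HR} & $O(\log n\,(\log\log n)^2)$ \cite{HHKPT} & $\log^{o(1)}n$\\\hline
$2$-edge connectivity & $O(1)$ \cite{HR} & $O(\log^2 n\,(\log\log n)^2)$ \cite{HRT} & $\log^{o(1)}n$\\\hline
biconnectivity & $O(1)$ \cite{HR} & $O(\log^2 n\,(\log\log n)^2)$ \cite{HNRS} & $\log^{o(1)}n$\\\hline
\end{tabular}
\caption{Time per edge when all edges are deleted. Our bounds and that of \cite{HHKPT} are randomized.}\label{tab}
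\end{table}

\paragraph{Decremental connectivity} is also well understood in graphs with many edges. Thorup~\cite{Th} achieved total time $O(m\log(n^2/m))+n\log^{O(1)}n$, and Aamand et al.~\cite{AKL} achieved $O(m)+n\log^{O(1)}n$. Both results cover $2$-edge connectivity. They do not cover biconnectivity, and they give no improvement when $m=O(n)$. Polylogarithmic fully dynamic algorithms for all three problems are given in~\cite{HLT}; see~\cite{MPY} for recent worst-case bounds.

\paragraph{Our results.} We work on a word RAM with $\Omega(\log n)$-bit words.

\begin{theorem}\label{thm:main}
There is a randomized data structure that preprocesses a simple graph with $n$ vertices and $m$ edges, and handles any sequence of edge deletions, in expected total time
\[(m+n)\,2^{O(\sqrt{\log\log n\,\log\log\log n})}.\]
It answers pairwise biconnectivity, $2$-edge connectivity and connectivity queries in worst-case time $2^{O(\sqrt{\log\log n/\log\log\log n})}$. For any fixed $c$, all answers are correct with probability $1-O(n^{-c})$.
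\end{theorem}

This proves the conjecture of \cite{LS} for Monte Carlo algorithms, and extends it to biconnectivity. It does not decide whether constant time is possible, but it rules out every lower bound of the form $\log^{\varepsilon}n$ for such algorithms.

\subsection{Techniques}

We shrink the graph by a polylogarithmic factor, so that a fully dynamic algorithm becomes affordable. This is done in rounds. Each round picks sparse random \emph{seeds}. Vertices farther than $D$ from all seeds have small balls, so they can be cut into small pieces along roughly a $1/D$ fraction of the edges. All other vertices are absorbed into a few large \emph{cores}, and each of them carries a \emph{label} that names its core.

The first difficulty is to detect when a core splits. Sampling and sketching can do this cheaply in a dense decremental graph. However, vertices change labels, so the graph on the labels also receives insertions. Our main idea is to sort its edges into polylogarithmically many \emph{levels}, so that every inserted edge is, at that moment, redundant given the lower levels. Each level then behaves decrementally. An update costs very little outside its own level, and no part of the data structure influences its own input.

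The second difficulty is that label changes compound from round to round. A round multiplies the number of changes per edge by about $D$, and divides the number of edges by about $D$. The product grows only by $(\log\log n)^{O(1)}$ per round. Balancing this loss against $D$ gives the running time.

The third difficulty is cutvertices. There are few vertices of high degree, and we handle their failure by using pairs of them as labels and by a sketch that can ignore any one vertex. For vertices of low degree, we remove many at once, chosen at random, and use connectivity in what remains to certify that most of them are not cutvertices. The uncertified vertices lie mostly in pendant parts and in chains of blocks, and two vertices suffice to represent a chain.

\paragraph{Related techniques.}
Sampled certificates for decremental connectivity are due to Thorup~\cite{Th}. Aamand et al.~\cite{AKL} combined layers of samples with cut sketches~\cite{AGM,KKM}, and Section~\ref{sec:links} adapts their argument to moving edges and a failing vertex. We also use Even--Shiloach trees~\cite{ES} with random tie-breaking~\cite{BKS,FG}, balls of random radius~\cite{Ba}, repeated clustering and contraction~\cite{AKPW}, and random removal of elements to cover failures~\cite{WY}. Discarding pendant blocks and shortening chains of blocks follows the compressed BC-forests of~\cite{GIS,HR}.

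\paragraph{Paper outline.}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:links} handles one level, and Section~\ref{sec:labels} builds the labels and the levels. Sections~\ref{sec:contract} and~\ref{sec:soften} give the two reductions that make up a round. Section~\ref{sec:all} assembles the data structure, and Section~\ref{sec:concl} derives Theorem~\ref{thm:main}.

\section{Preliminaries}\label{sec:prelim}

A \emph{network} $\Gamma$ is a multigraph in which each node is \emph{soft} or \emph{hard}. A \emph{failure} $x$ is a hard node or nothing; in the latter case $\Gamma-x=\Gamma$. Two nodes are \emph{inseparable} if they are connected in $\Gamma-x$ for every failure $x$ other than themselves.

A \emph{block} is a maximal set of pairwise inseparable nodes. The blocks arise from the usual biconnected components by merging at soft cutvertices. So the node--block incidence graph is a forest, each soft node lies in one block, and a simple path between two nodes of a block stays in the block.

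A \emph{label} is a soft node, or a pair of distinct inseparable hard nodes. It lies in a unique block, and no failure removes all of it.

\begin{theorem}\label{thm:net}
A network with $m$ nodes and edges in total can be maintained under edge deletions in expected total time $m\,2^{O(\sqrt{\ell\log\ell})}$, where $\ell=\log\log m$. Inseparability queries take $2^{O(\sqrt{\ell/\log \ell})}$ worst-case time and are correct with high probability.
\end{theorem}

We assume that $m$ is large and that the deletions are fixed in advance. For a large constant $C$, put
\[D=2^{\lceil\sqrt{\ell\log\ell}\rceil},\qquad K=2^{\lceil\ell^2\rceil},\qquad q=\lceil\log m\rceil^{C},\qquad \kappa=q^3,\qquad k\in\{q,q^4\}.\]
The notation $\Ot$ hides factors $\ell^{O(1)}$, such as powers of $\log K$. The symbol $\Lambda$ stands for a factor $\log^{O(1)}m$ whose exponent \emph{does not depend on $C$}; it may differ between occurrences. We choose $C$ last, so that every term $m\Lambda/q$ is $O(m)$.

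Bounds on total time and total counts are in expectation. ``With high probability'' (whp) means with probability $1-m^{-c}$ for a constant $c$ as large as we like. We abort after $m^2$ steps of update time, so events that fail whp do not affect the expectations.

We use the following result as a black box \cite[Theorem~1]{HNRS} (see also \cite{HLT}). A graph on $n$ vertices can be maintained deterministically under edge insertions and deletions, in $\log^{O(1)}n$ amortized time per operation, so that one can test whether $a$ and $b$ are connected and find the cutvertex nearest to $a$ that separates them, if there is one. This extends to networks by replacing each soft node with two twins, as in~\cite{HR}, and to a growing node set by periodic rebuilding.

\begin{lemma}\label{lem:blocks}
Let an initially empty network undergo $s$ operations of the following kinds: add a node with edges to at most two old nodes, which are inseparable; add an edge between inseparable nodes; delete an edge; create or destroy a \emph{marker}, which is a stored label that is promised to remain a label. Let $N$ be the number of nodes, let $\omega\ge1$, and let $\sigma=s+\omega N$. The blocks can be maintained in total time $\sigma\log^{O(1)}\sigma$ with the following properties.
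\begin{enumerate}
\item The block containing a given soft node or two given nodes, if any, is found in $O(1)$ time. A marker can be moved within its block in $O(1)$ time, and such moves do not count towards $s$.
\item A deletion is reported as a sequence of \emph{splits}. A split at a failure $x$ replaces a set $B$ by two parts $B'$ and $B''$ that share only $x$. Each of $B'-x$ and $B''-x$ is connected, and they lie in different components of $\Gamma-x$.
\item The nodes, edges and markers of $B'$ are listed. Counting each node $\omega$ times, all lists have total length $O(\sigma\log\sigma)$. Moreover, $\sum\min(|B'|,|B''|)=O(N\log N)$.
\end{enumerate}
A part consisting of one hard node may be kept as a block of its own.
\end{lemma}
\begin{proof}
Additions never merge blocks. After an edge $ab$ is deleted, its block is unchanged, or falls into two components, or becomes a chain of blocks from $a$ to $b$. The black box tells us which case holds, and gives the separators nearest to $a$ and to $b$. We search the two end blocks in parallel, spending $\omega$ steps per node and one per edge or marker. The one that finishes first is split off as $B'$, and we repeat on the remainder.

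Give a set $B$ the measure $\omega(|B|-1)$ plus its number of edges and markers. The measures of the parts sum to at most that of $B$, and a search costs $O(\omega)$ plus a constant times the smaller measure. There are $O(N)$ splits, since each decreases $\sum_B\max(2|B|-3,0)$. The usual smaller-half argument gives both bounds in item 3.

For item 1, keep the incidence forest rooted at blocks, and store the lists of edges and markers at its incidences. If the parent of $B$ lies in $B'-x$, then $B'$ takes the place of $B$ and $B''$ hangs below it at $x$. Otherwise $B'$ hangs below $x$. If $x$ is nothing, the hanging part becomes a root. This changes $O(|B'|)$ pointers.
\end{proof}

\section{Sparsifying a set of moving links}\label{sec:links}

\begin{definition}
A \emph{top graph} is a network $H$ with a fixed set of hard nodes that changes in steps. A step first adds some soft nodes, each joined by temporary edges to the nodes of an old label. Call the result $H^+$. The step then adds edges between nodes that are inseparable in $H^+$. Finally it deletes edges, including all the temporary ones.
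\end{definition}

A \emph{link} is a set of at most five nodes of $H$. For a collection $E$ of links, $H+E$ is obtained by adding a clique on each link. In a step, links may be inserted, deleted, or \emph{moved} to other sets of nodes. We call $E$ \emph{admissible} for $H$ if in every step:
\begin{description}
\item[(A1)] each inserted link lies in a block of $H^+$; and
\item[(A2)] if a link moves from $A$ to $A'$, then for every failure $x$, the sets $A-x$ and $A'-x$ meet the same components of $H^+-x$.
\end{description}
In particular, a move may replace a label by another label in the same block of $H^+$.

\begin{lemma}\label{lem:links}
Let $H$ be a top graph with $N$ nodes and $h$ updates in total. Let $E$ be admissible, with $u$ updates in total and at most $\Lambda$ moves per link. We can maintain $E^*\subseteq E$ so that, whp, $H+E^*$ is a top graph with the same components as $H+E$ under every failure. The set $E^*$ undergoes $(kN+u/k)\Lambda$ updates, and the total time is $\Ot(u)+(h+k^2N+u/k)\Lambda$.
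\end{lemma}
\begin{proof}
Let $r=\lceil2\log m\rceil+1$ and let $\delta=\Theta(k\log m)$ be large enough. An inserted link joins each of the samples $S_1,\dots,S_{r+1}$ independently with probability $1/k$. Let $S$ be their union. We maintain the blocks of $H+S$ by Lemma~\ref{lem:blocks}, with $\omega=k^2$.

In each step we first perform all additions, insertions and moves. By admissibility, these neither merge nor split blocks, and a link that lay in a block still does. We then perform the deletions one at a time, in an order that does not depend on the samples.

The set $E^*$ consists of $S$ and the links that have at some time ceased to lie in a block. All other links are \emph{hidden}. Hidden links are redundant under every failure, and all edges added to $H+E^*$ join nodes that were already inseparable. It remains to find, at a split of $B$ at $x$, the hidden links that meet both $Z=B'-x$ and $Z'=B''-x$.

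\emph{Two properties of the samples.} Fix a moment and a failure $x$, and remove $x$ from the graph and from all links. A link \emph{leaves} a set if it has a node inside and a node outside it. For $0\le i\le r$, let $\Pi_i$ be the partition of the nodes into components of $S_1\cup\dots\cup S_i$. Put $X_0=\emptyset$. Call $Q\in\Pi_i$ \emph{thin} if at most $\delta$ links outside $X_i$ leave it. Let $X_{i+1}$ consist of $X_i$ and all links leaving thin parts of $\Pi_i$. We claim that whp:
\begin{enumerate}
\item[(i)] every part of $\Pi_r$ is thin;
\item[(ii)] if $Q\in\Pi_i$ and $W$ is a component of $(H+S)-x$ disjoint from $Q$, then at most $\delta$ links meet both $Q$ and $W$.
\end{enumerate}

For (i), let $n_i$ count the parts of $\Pi_i$ that are left by a link outside $X_i$. The sample $S_{i+1}$ is independent of $\Pi_i$ and $X_i$. So whp it joins every non-thin part to another part counted by $n_i$. Every part counted by $n_{i+1}$ contains a non-thin part of $\Pi_i$. Hence $n_{i+1}\le n_i/2$ and $n_r=0$.

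For (ii), reveal $S_1,\dots,S_r$, fix $Q$, and reveal $S_{r+1}$ on the links that avoid $Q$. Consider the graph formed by $H$ and the sampled links that avoid $Q$, with $Q$ and $x$ removed. Any $W$ as in (ii) is a component of this graph. If more than $\delta$ links join such a component to $Q$, then whp one of them is in $S_{r+1}$, and the component cannot be $W$.

A union bound gives (i) and (ii) for all moments and failures. Applying (ii) to singletons shows that at most $\delta\min(|Z|,|Z'|)$ links meet both $Z$ and $Z'$. So $O(\delta N\log N)$ unsampled links ever enter $E^*$, which gives the bound on its updates.

\emph{Sketches.} Work in a prime field of size $m^{O(1)}$. The \emph{sketch} of a vector $v$, indexed by nonzero field elements, is $\sum_j v_j/(1-jz)\bmod z^{40\delta}$. It is linear in $v$. If $v$ has at most $20\delta$ nonzero entries, it can be recovered from its sketch in expected time $\delta^2\Lambda$, by rational reconstruction and root finding. A batch of $\delta$ changes to $v$ can be applied in time $\delta\log^{O(1)}\delta$, by adding the fractions along a balanced tree. See~\cite{GG} for these operations. With a buffer, each change thus costs $\Ot(1)$.

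Identify the nodes with distinct nonzero field elements, and the empty failure with $0$. Each hidden link has one coordinate for each pair $a<b$ of its nodes. In that coordinate it contributes the polynomial $(a-\xi)(b-\xi)$ to $a$, and its negative to $b$. For each node--block incidence, we sum the contributions of the hidden links in the block, and store a sketch for each of the three coefficients in $\xi$. Updating a hidden link takes $\Ot(1)$ amortized time.

For $Q\subseteq Z$, sum these sketches over $Q$ and set $\xi=x$. Pairs inside $Q$ cancel, and pairs containing $x$ vanish. The nonzero coordinates are exactly the pairs of hidden links of $B$ with one node in $Q$ and the other in $B-Q-x$. Each link has at most ten pairs.

\emph{Decoding.} For $i=0,\dots,r$, compute the components of $Z$ under $S_1\cup\dots\cup S_i$. Since simple paths do not leave $B$, these are the nonempty sets $Q\cap Z$ with $Q\in\Pi_i$. For each of them, sum the sketches, subtract the links found so far, and attempt recovery. We check every reported link and discard false reports.

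We claim that before round $i$ we have found all hidden links of $X_i$ that lie in $B'$. Assume this, and let $Q\in\Pi_i$ be thin. An unknown hidden link of $B$ that leaves $Q\cap Z$ is either outside $X_i$ or meets $Z'$. By thinness and (ii), there are at most $2\delta$ such links, so recovery succeeds. This proves the claim for $i+1$. In round $r$ all parts are thin, so we find every hidden link that meets $Z$ and $Z'$.

We remove these links from the sketches and put them in $E^*$. The sketches of $x$ in $B'$ are now the negated sums over $Z$, and subtraction gives its sketches in $B''$. The split costs $k^2\Lambda$ per listed node and $\Lambda$ per listed edge. Lemma~\ref{lem:blocks} gives the stated time.
\end{proof}

\section{Cores and labels}\label{sec:labels}

\subsection{Instances}

Our reductions produce networks in which soft nodes can split. We call a changing network \emph{refining} if each step comes with a \emph{projection} $\pi$ to the network before the step, as follows.
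\begin{itemize}
\item An old node projects to itself. A new node projects to a soft node.
\item An edge $uw$ projects to an edge between $\pi(u)$ and $\pi(w)$, or to the node $\pi(u)=\pi(w)$. An old edge projects to itself, although its ends may have moved to new nodes.
\end{itemize}
A walk therefore projects to a walk that is no longer and visits no additional hard node. Ancestors and descendants refer to $\pi$, and the \emph{history} of a node is the sequence of its ancestors.

A step can be fed to Lemma~\ref{lem:blocks}. Join each new node to its projection by a temporary edge, add the new and moved edges, move the markers, and then delete what should not be there.

\begin{definition}
An \emph{instance} consists of a top graph $H$ and a refining network $\Gamma$ with three kinds of nodes:
\begin{itemize}
\item the \emph{heavy} nodes, which are the hard nodes of $H$;
\item the \emph{cores}, one soft node for each block of $H$ that contains a label;
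\item the \emph{plain} nodes.
\end{itemize}
A core is adjacent to the heavy nodes of its block, and projects to the core of the block of $H^+$ that contains it. Every other edge has a plain end, and is \emph{active} unless its other end is heavy. No two hard nodes of $\Gamma$ are adjacent. Either there are no heavy nodes, or there are no plain hard nodes.

Each edge with a plain end has an integer weight between $1$ and $\kappa$. The edges that project to such an edge $e$ have total weight at most that of $e$, and each new one has at most half that weight. The weights at a plain hard node sum to at most $\kappa$.
\end{definition}

An algorithm is told the updates to $H$, and the updates to the plain nodes and their edges, with projections. A core is always specified by \emph{some label in its block}. Thus an edge at a core carries a label, which may change over time, and the splitting of a core is not an update to its edges.

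The \emph{generation} of an edge is $\gen(e)=\lfloor\log(\kappa/w_0)\rfloor$, where $w_0$ is its weight at creation. A new edge that projects to a weighted edge has a larger generation than that edge. By induction on the weight, a plain hard node has at most $2\kappa$ edges over its lifetime.

A plain node that projects to a core forms, with all its descendants, a \emph{family}. We measure an instance by the following quantities.
\begin{center}
\begin{tabular}{ll}
$s$ & the number of updates to plain nodes and their edges, other than label changes\\
$a$ & the number of active edges ever created\\
$\rho\ge1$ & a bound on the number of label changes of any one edge\\
$F$ & a bound on the number of nodes and incident edges that any family ever has\\
$h$, $N$ & the numbers of updates and of nodes of $H$
\end{tabular}
\end{center}
Section~\ref{sec:all} verifies that all our instances satisfy
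\begin{equation}\label{eq:standing}
s\le m\Lambda,\qquad \rho\le\Lambda,\qquad \kappa k^4F\le K,\qquad h\le m\Lambda/k,\qquad N\le m\Lambda/k^3,
\end{equation}
and we assume this from now on. The input to each construction is independent of the random choices made in that construction.

\subsection{Labelling the nodes near a seed}

Declare each family \emph{seeded} independently with probability $k^{-3}$. A fixed set that meets more than $k^4$ families avoids all seeded nodes with probability at most $e^{-k}$. A union bound gives the following.

\begin{observation}\label{obs:balls}
Consider breadth-first balls in the graph of plain soft nodes, or in the graph of all plain nodes except one. Whp, at all times, every such ball without a seeded node meets at most $k^4$ families.
\end{observation}

An \emph{anchor} is a plain soft node with at least two distinct heavy neighbours. The \emph{depth} of a soft node is its distance, along soft nodes, to the nearest core, anchor or seeded node. Depths never decrease along a history. A soft node is \emph{covered} if its depth is at most $D$.

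\begin{lemma}\label{lem:labels}
In total time $D^{O(1)}(m+s+\rho a)$ we can maintain the depths up to $D$, a top graph $H^*\supseteq H$, and a label $\lab(w)$ of $H^*$ for each covered node $w$. For a core, $\lab$ is the label by which it is specified. The following hold, the first and last whp.
\begin{enumerate}
\item The block of $\lab(w)$ contains the heavy neighbours of $w$ and the labels of its covered neighbours. Conversely, the heavy nodes in a block and the covered nodes labelled in it are pairwise inseparable in $\Gamma$.
\item There is $\rho^*=\Ot(D\rho)$ such that, along the plain part of any fixed history, the label changes more than $\rho^*$ times with probability at most $K^{-2}$.
\item At most $m\Lambda/k$ plain hard nodes are ever \emph{marked}. If a plain hard node $x$ is unmarked, its neighbours of depth less than $D$ are connected in $\Gamma-x$.
\end{enumerate}
Compared with $H$, the graph $H^*$ has $O(s/k^3)$ more nodes and $(kN+s/k)\Lambda$ more updates.
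\end{lemma}

\begin{proof}
\emph{Seeds.} Move the seeded soft nodes and their edges into $H$. Subdivide each active edge at such a node by a new soft node of $H$. If the other end stays plain, this midpoint becomes the label of the edge. If the other end is a core, join the midpoint to the label of that end.

A seeded node projects to a seeded node or to a core. We attach it, and any new midpoints next to it, there by temporary edges. By the projection property, all added edges then join inseparable nodes. The result is an instance with the same connectivity under every failure, in which no plain soft node is seeded. It has $O(s/k^3)$ more top nodes and $s\Lambda/k^3$ more top updates, and $\rho$ grows by at most one.

\emph{Labels.} Give all edges and heavy nodes random priorities. The label of an anchor is the pair of its two heavy neighbours of smallest priority.

For a covered node $w$ of positive depth, consider the soft paths from $w$ to a core or an anchor. Choose the one that lexicographically minimizes the \emph{key}: its length, then the generation of its last edge, then the priority of that edge. The last edge is the \emph{source} of $w$, and $\lab(w)$ is the label at its far end.

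We treat a plain hard node in the same way, using only the paths whose second node has depth less than $D$, if there are any. We assign it depth $D+1$. A heavy node $y$ gets depth $-1$ and $\lab(y)=\{y\}$. Let $Y(w)$ be the set of heavy neighbours of $w$ if its depth is between $1$ and $D$, and the empty set otherwise. Then $|Y(w)|\le1$. The \emph{counter} $c(w)$ is the number of steps in the history of $w$ in which its source, its set $Y$, or its label as an anchor changed.

\emph{Few changes.} Projecting paths shows that keys never decrease along the soft part of a history, nor during the life of a hard node. The first two entries of the key do not depend on the priorities, and they take $\Ot(D)$ values. While they are constant, the set of edges that attain them only shrinks, because a new such edge would project to one of smaller generation. By Observation~\ref{obs:balls}, this set has at most $K$ elements. The set of heavy neighbours of an anchor also shrinks and has at most $K$ elements.

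Suppose a set of at most $K$ elements shrinks independently of their priorities, and let $R$ count the changes to its two smallest elements. Reversing time shows that $R$ is at most a sum of independent indicators with means at most $2/i$, for $i\le K$. Hence $\mathbb E\,2^R\le(K+1)^2$.

Apply this to each of the $\Ot(D)$ periods, and to the anchors at the far ends of all candidate sources. With probability at least $1-K^{-2}$, the counter is $\Ot(D)$ and each source changes its label at most $\rho+\Ot(1)$ times. This proves item 2. The same argument bounds all counters and all numbers of label changes by $\Lambda$ whp.

Since keys only increase, an Even--Shiloach tree~\cite{ES} maintains them. A node counts the edges that support its key, and scans its active edges when it is created or when this count reaches zero. Each source keeps a list of the nodes that use it, so that label changes can be passed on. This fits in the stated time.

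\emph{Links and levels.} The following edges get a link: active edges between covered nodes, edges from an anchor to a heavy node, and edges from a plain hard node to a node of depth less than $D$. Let $e=wu$ be such an edge, where $w$ has depth $i$ and $u$ has depth at most $i$.
\begin{itemize}
\item If $u$ has smaller depth, then $e$ is a \emph{down-edge} of $w$. Its link is $\lab(w)\cup\lab(u)\cup Y(w)$, and its \emph{level} is $(i,c(w),\gen(e))$.
\item Otherwise its link is $\lab(w)\cup\lab(u)$, and its level is $(i+\frac12,0,\gen(e))$.
\end{itemize}
Levels are ordered lexicographically, and there are $\Lambda$ of them. When the level of an edge changes, its link is deleted from the old level and inserted in the new one. Any other change is a move. There are $\Ot(s+D\rho a)$ link updates in total.

We apply Lemma~\ref{lem:links} to the levels in increasing order. The top graph for a level is $H$ together with the links selected at lower levels. By induction, it has the same components under every failure as $H$ together with \emph{all} links of lower levels.

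\emph{Admissibility.} Fix a step and a level. Call two sets \emph{equivalent} if they lie in a common block of $H^+$ together with the old links of lower levels. This relation is transitive on labels. We use the following observation about a node $v$ of new depth $i\ge0$.

\begin{quote}
$(*)$ Project the path that defines the key of $v$; it is trivial if $i=0$. The old links along the resulting walk, with the old links of first coordinate $0$ at its last node, put the new label of $v$ in a block with the old label of $\pi(v)$. All links along the walk have first coordinate less than $i$, except that the first may belong to a down-edge of $\pi(v)$ if $\pi(v)$ had depth $i$.
\end{quote}

Indeed, each link along the walk contains the labels of both ends of its edge. The walk ends at a core whose block in $H^+$ contains the new label, or at an anchor adjacent to both nodes of the new label. All its nodes after the first had depth less than $i$.

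Now let $e=wu$ have the given level after the step. Suppose first that its first coordinate is $i+\frac12$. By $(*)$, the labels of $w$ and $u$ are equivalent to the old labels of their projections. If $e$ projects to a node or to an edge of lower level, we get (A1). Otherwise $e$ is an old edge of the same level, and we get (A2).

Suppose next that $e$ is a down-edge of $w$, where $w$ has depth $i\ge1$. By $(*)$, the label of $u$ is equivalent to the old label of $\pi(u)$. There are two cases.
\begin{itemize}
\item \emph{The node $\pi(w)$ had the same depth and counter as $w$.} Then $\pi(e)$ is a down-edge of $\pi(w)$, and the source and the set $Y$ are unchanged. By $(*)$ for the far end of the source, the label of $w$ is equivalent to the old label of $\pi(w)$. If $e$ is old, this gives (A2). If $e$ is new, then $\pi(e)$ has a smaller generation and so a lower level, which gives (A1).
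\item \emph{The node $\pi(w)$ had a smaller depth or counter.} Then the link of $e$ is new at this level, and all down-edges of $\pi(w)$ had lower levels. By $(*)$, the label of $w$ is equivalent to the old label of $\pi(w)$. So is the label of $u$, because $\pi(e)$ is a node or an edge of lower level. A node of $Y(w)$ was adjacent to $\pi(w)$, so it lay in the link of a down-edge of $\pi(w)$, or in its block if $\pi(w)$ is a core. This gives (A1).
\end{itemize}

Finally let $w$ be an anchor and $u$ heavy. If $\pi(w)$ is an anchor with the same counter, the link equals the old link of $\pi(e)$, which is $e$ itself or has a lower level. Otherwise $\pi(w)$ is a core, or an anchor whose down-edges had lower levels. Then all heavy neighbours of $w$ lay in one block, and we get (A1).

\emph{Conclusion.} Let $H^*$ consist of $H$ and the selected links with first coordinate less than $D+1$. The first half of item 1 holds because of the links we defined. For the second half, the nodes of each of these links are joined in $\Gamma$ through soft nodes only, as are the ends of each edge of $H$.

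Mark a plain hard node as soon as one of its links is selected. If $x$ is unmarked, the labels of its neighbours of depth less than $D$ are connected by $H$ and the selected links. Each of these links is realized in $\Gamma-x$. This proves item 3. The remaining bounds follow by summing Lemma~\ref{lem:links} over the levels and using~\eqref{eq:standing}.
\end{proof}

\section{Contracting the soft nodes}\label{sec:contract}

Let $\varphi=4\ln K/D$. To \emph{carve} a ball from a plain node, grow it breadth-first, one layer at a time, and stop after each layer with probability $\varphi$. The stop is \emph{forced} if the radius has reached $D-1$, or if the next layer would bring in a core or make the ball meet more than $k^4$ families. The radius reaches $D-1$ with probability at most $K^{-2}$. Carving takes time linear in the number of edges at the ball, and the ball and its descendants have at most $K$ nodes and edges over all time.

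We always carve in a subgraph that excludes the earlier balls and their descendants. The edges of that subgraph that leave the ball are \emph{cut}, and so are their descendants.

\begin{observation}\label{obs:carve}
The expected number of cut edges is at most $\varphi a$ plus $K$ times the expected number of forced stops.
\end{observation}
\begin{proof}
Fix an active edge. Consider the first layer, of any ball, that contains an end of this edge or of its ancestor at that time. The edge can be cut only if that ball stops right after this layer. An unforced stop has probability $\varphi$, and a forced stop cuts at most $K$ edges.
\end{proof}

\begin{lemma}\label{lem:contract}
Consider an instance in which $b$ edges are ever incident with plain hard nodes. In total time $D^{O(1)}(m+s+\rho a)$ we can maintain an instance with top graph $H^*$ and
\[s'=\Ot(s),\qquad a'\le b+\Ot(a/D)+m\Lambda/q,\qquad \rho'=\Ot(D\rho),\qquad F'=O(k^4F).\]
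An inseparability query reduces in $O(1)$ time to one query in the new instance.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:labels}. We maintain disjoint \emph{pieces} of plain soft nodes. A new soft node belongs to the piece of its projection, if there is one. At the end of each step, while some soft node outside the pieces is uncovered, we carve a ball from it among the soft nodes outside the pieces, and make the ball a piece. A covered plain node outside the pieces also becomes a piece, by itself, when the label changes along its history exceed $\rho^*$.

To obtain $\Gamma'$, contract each connected component of a piece to a plain soft node. Replace every other soft node by the core of $H^*$ that contains its label. Keep the hard nodes. Keep the edges that still have a plain end and are not loops, with their weights. By item 1 of Lemma~\ref{lem:labels}, this preserves connectivity under every failure, so queries carry over.

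We check that $\Gamma'$ is refining. A component of an old piece projects into one old component of that piece. A new piece projects to a connected set of nodes that were outside the pieces, and hence covered. So it projects into one core of $H^*$, for which we know a label. A new hard node projects to the image of its projection in $\Gamma$. Edges inherit their projections, and the descendants of a kept edge are kept, so the weight conditions hold.

We maintain the components of each piece by Lemma~\ref{lem:blocks}, with a marker for each end of a kept edge. A piece undergoes $K^{O(1)}$ operations, so each costs $\Ot(1)$ amortized time and causes $\Ot(1)$ updates to $\Gamma'$. A family of $\Gamma'$ comes from at most $k^4$ families of $\Gamma$. An edge changes its label $O(\rho+\rho^*)$ times.

An active edge of $\Gamma'$ has a hard end, or is cut, or leaves a piece that was created because of too many label changes. The last event has probability at most $2K^{-2}$ for each edge. We carve at most $s$ balls, and by Observation~\ref{obs:balls} a stop can be forced only by the radius. Observation~\ref{obs:carve} now gives the bound on $a'$.
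\end{proof}

\section{Softening the hard nodes}\label{sec:soften}

Lemma~\ref{lem:contract} makes progress when few edges meet plain hard nodes. We now arrange this.

\begin{lemma}\label{lem:soften}
Consider an instance without heavy nodes, with $k=q^4$. In total time $D^{O(1)}(m+s+\rho a)$ we can maintain an instance with the same top graph and
\[s'=\Ot(s),\qquad a'=O(a),\qquad \rho'=\rho,\qquad F'=O(\kappa F),\]
in which only $\Ot(a/D)+m\Lambda/q$ edges are ever incident with hard nodes. An inseparability query reduces in $O(1)$ time to at most three queries in the new instance.
\end{lemma}

The proof takes up the rest of this section.

\subsection{Local blocks}

Choose the seeds once. Take $T=2\log K$ independent random colourings of the hard nodes with $D^2$ colours. For each colouring and each colour, regard the hard nodes of all other colours as soft, and apply Lemma~\ref{lem:labels}.

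Let $e=xu$ be an edge with $x$ hard. It \emph{passes} a colouring if $u$ has depth less than $D$ in the structure for the colour of $x$. It is \emph{tight} if it passes the first colouring and $x$ is unmarked in that structure. The other ends of the tight edges at $x$ are connected in $\Gamma-x$.

A \emph{route} for $e$ is a path of length less than $D$ in $\Gamma-x$ from $u$ to a core or a seeded node. The edge is \emph{unlucky} in a colouring if at some time it has a route but does not pass. To bound the probability of this, fix a route at the last time that $e$ has one. If no hard node on it has the colour of $x$, then its projections show that $e$ passes at that time and at all earlier times when $x$ is its end. So $e$ is unlucky with probability at most $1/D$, independently in each colouring.

Every edge is \emph{loose}, or belongs to a \emph{piece}, or belongs to the \emph{rest}. The cores belong to the rest, and new nodes and edges inherit the status of their projections. At the end of each step we repeat the following while the rest contains a non-tight edge $e=xu$ with $x$ hard.
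\begin{itemize}
\item If $e$ passes some colouring, make it loose.
\item Otherwise carve a ball from $u$ in the rest minus $x$, and make the cut edges loose. The ball and $x$, with the remaining edges of the rest among them, form a new piece. The ball leaves the rest, while $x$ stays in it as well.
\end{itemize}

Let $b$ be the number of edges that are ever loose. An edge loosened by the first rule is unlucky in the first colouring or has a marked end. Each edge has $O(\log\kappa)$ distinct ancestor edges. So this rule accounts for $\Ot(a/D)+2\kappa\,m\Lambda/k$ loose edges.

Each edge triggers the second rule at most once. Unless it is unlucky in all $T$ colourings, it has no route at that time, and Observation~\ref{obs:balls} shows that only the radius can force a stop. So there are at most $2a/K^2$ forced stops in expectation. Observation~\ref{obs:carve} gives
\[b=\Ot(a/D)+m\Lambda/q .\]

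The \emph{local blocks} are the blocks of the pieces, together with the rest, which counts as a single local block. We maintain the blocks of each piece by Lemma~\ref{lem:blocks}. A new piece starts as one block, by means of a temporary soft node joined to all its nodes, and we view its creation as a split of the rest at $x$. Thus local blocks change only by gaining new nodes and by splits, and their incidence graph is a forest. At the end of every step:
\begin{description}
\item[(L)] If two edges at a hard node $x$ belong to the same local block, their other ends are connected in $\Gamma-x$.
\end{description}
For the rest, this holds because the edges are tight.

\subsection{Dead blocks and chains}

Each local block is \emph{regular}, \emph{dead}, or part of a \emph{chain}. The rest is regular. Some hard nodes get \emph{flagged}, and some flagged nodes become \emph{junctions}; both properties are permanent. A hard end of a loose edge is a junction.

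The \emph{valence} of a set of nodes is the number of its flagged nodes plus twice the number of ends of loose edges at its soft nodes. We add $2$ for the set that contains the cores.

The parts of a dead block are dead. Suppose a non-dead block $B$ splits at $x$ into $B_1$ and $B_2$, and let $v_i$ be the valence of $B_i-x$. We apply the first rule that fits.
\begin{enumerate}
\item If $x$ is nothing or some $v_i$ is $0$, the parts with $v_i=0$ become dead. The other parts keep the status of $B$.
\item If $B$ belongs to a chain, both parts belong to that chain, and we flag $x$.
\item If $x$ is unflagged and some $v_i$ is $1$, fix such an $i$ and let $p$ be the flagged node of $B_i$. If $p$ is a junction, $B_i$ starts a new chain from $p$. Otherwise $B_i$ is appended to the chain that ends at $p$. We flag $x$, and the chain now ends at $x$. The other part stays regular.
\item Otherwise both parts stay regular, and $x$ becomes a junction.
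\end{enumerate}
The nodes flagged by rules 2 and 3 are the \emph{joints} of the chain. The nodes in the blocks of a chain, other than its start and its end, are its \emph{inner} nodes.

New loose edges arise only in the rest or as descendants of loose edges. So the rules maintain the following invariants.
\begin{itemize}
\item An unflagged node lies in at most one non-dead block. A joint that is not a junction lies in at most two.
\item A chain block has at most two flagged nodes, and no loose edge at a soft node. An inner node lies in no non-dead block outside its chain, and never becomes a junction.
\item A part that dies meets the non-dead blocks and the loose edges in at most one node, which is hard. This stays true afterwards.
\end{itemize}
Let $\Gamma_1$ consist of the non-dead blocks and the loose edges. By the last invariant, dead blocks are not contained in larger blocks of $\Gamma$, apart from single hard nodes. Also, two nodes of $\Gamma_1$ are connected in $\Gamma-x$ exactly when they are connected in $\Gamma_1-x$.

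\begin{observation}\label{obs:count}
Rule 4 is applied $O(b)$ times, and $O(b)$ chains are started.
\end{observation}
\begin{proof}
Sum $\max(2v-5,0)$ over the regular blocks, where $v$ is the valence of the block. Each loose edge raises this potential by $O(1)$, and rules 1--3 do not raise it. Consider rule 4. If $x$ was unflagged, then $v=v_1+v_2$ with $v_1,v_2\ge2$, and the parts contribute $(2v_1-3)+(2v_2-3)=2v-6$. If $x$ was flagged, then $v=v_1+v_2+1$, and the parts contribute at most $(2v_1-2)+(2v_2-2)=2v-6$. In both cases the potential drops.

Starting a chain uses up an incidence between a junction and a regular block. Each loose edge and each application of rule 4 creates $O(1)$ such incidences, and nothing else creates any.
\end{proof}

\subsection{The new instance}

All junctions are \emph{exposed}, and so are the first two joints created in each chain. We obtain $\Gamma'$ from $\Gamma$ by deleting the edges of dead blocks and changing the hard nodes as follows.
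\begin{itemize}
\item An unexposed hard node is replaced by one soft \emph{hub}, which takes all its edges.
\item An exposed node $x$ gets one soft hub for each loose edge at $x$, and one for each non-dead block with edges at $x$. Each hub takes the corresponding edges, and is joined to $x$ by a \emph{spoke}. The weight of the spoke is the total weight of those edges.
\end{itemize}

Hubs only split, and a newly exposed node projects to its former hub. If $x$ is new in $\Gamma$, then $x$ and its hubs project to $\pi(x)$. When a hub with a spoke splits, the part of largest weight keeps the old spoke. So $\Gamma'$ is refining and satisfies the weight conditions.

The only edges at hard nodes are the spokes. An exposed node gains a hub only through a loose edge or through rules 2--4, and rules 2 and 3 apply to it at most once. By Observation~\ref{obs:count}, there are $O(b)$ spokes in total.

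Valences and hubs are updated by scanning the listed part of each split. In addition, we scan a part when it dies, and the edges of a node when it is exposed. This gives the time bound and $s'=\Ot(s)$. A hard node gives rise to $O(\kappa)$ hubs and spokes, so $F'=O(\kappa F)$.

\subsection{Queries}

A \emph{guard} of a chain is an exposed inner joint. A chain with an unexposed joint has a guard, because at most one of its first two joints is its end. For each chain that has guards, fix one of them, $g$. Call the chain \emph{intact} if $g$ has two hubs and they are inseparable in $\Gamma'$, and \emph{broken} otherwise.

In $\Gamma_1$, a chain is attached to the other nodes only at its start and its end. So it is intact exactly when some cycle passes through it from start to end. If a chain block with at least two nodes lies in a larger block of $\Gamma$, then a path outside it joins its two flagged nodes, and such a cycle exists. Hence the blocks of a broken chain are blocks of $\Gamma$, apart from single hard nodes.

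To decide whether distinct nodes $u$ and $w$ are inseparable, we proceed as follows.
\begin{enumerate}
\item If they share a block of a piece, answer yes.
\item Otherwise, if one of them lies in no non-dead block, or is an inner node of a broken chain, answer no.
\item Otherwise ask the query in $\Gamma'$, representing an unexposed hard node by its hub.
\end{enumerate}
Each node that is not a junction records its at most two non-dead blocks. With Lemma~\ref{lem:blocks}, the procedure takes $O(1)$ time and at most three queries.

Step 1 is clearly correct. Step 2 is correct because every block of $\Gamma$ that contains the node in question is a block of a piece.

In step 3, both nodes lie in $\Gamma_1$. By (L), they are connected in $\Gamma'$ exactly when they are in $\Gamma$, and an exposed node separates them in $\Gamma'$ exactly when it does in $\Gamma$. It remains to show that if they are inseparable in $\Gamma'$, then no unexposed hard node $y$ separates them in $\Gamma$.
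\begin{itemize}
\item If $y$ is not a joint, it lies in at most one non-dead block, and (L) applies.
\item If $y$ is a joint of an intact chain, the cycle through the chain connects the two blocks at $y$ while avoiding $y$. Again (L) applies.
\item If $y$ is a joint of a broken chain, then $u$ and $w$ are not inner nodes of it. They differ from the guard, so some simple path in $\Gamma_1$ joins them and avoids the guard. This path uses no edge of the chain. If it visits $y$, it does so on two edges of one regular block, and by (L) it can be rerouted around $y$.
\end{itemize}
This completes the proof of Lemma~\ref{lem:soften}.\qed

\section{Decremental inseparability}\label{sec:all}

An instance with few active edges can be solved directly. Some care is needed, because we cannot afford polylogarithmic time for each label change.

\begin{lemma}\label{lem:last}
There is an absolute constant $c_0$ such that an instance can be maintained in total time $D^{O(1)}(m+s+\rho a)+O(a\log^{c_0}m)$, with inseparability queries in $O(1)$ time.
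\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:labels}, and replace every covered node by its core in $H^*$. As in Lemma~\ref{lem:contract}, this gives a refining network with the same answers. Anchors are covered, so each remaining plain node has at most one heavy neighbour, and we keep just one edge to it. A plain node without active edges is inseparable only from itself and that neighbour, so it need not be represented until a descendant of it has an active edge.

We make this network explicit. Maintain the blocks of $H^*$ by Lemma~\ref{lem:blocks}, with a marker for each end of an active edge at a core. A label change is a marker move and costs $O(1)$. An edge is reattached in the explicit network only when its marker is listed in a split. When a plain node splits, the part with most active edges keeps the explicit node.

By the smaller-half argument, the explicit network undergoes $O((a+h^*)\log m)$ updates, where $h^*\le m\Lambda/k$ counts the updates of $H^*$. We maintain its blocks by Lemma~\ref{lem:blocks}.
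\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:net}]
Subdivide every edge by a soft node, and make two copies of the network.
\begin{itemize}
\item In the first copy, the hard nodes of initial degree more than $\kappa$ are made soft. There are no heavy nodes, and $k=q^4$.
\item In the second copy, the hard nodes of initial degree at most $\kappa$ are made soft. The other $O(m/\kappa)$ hard nodes are heavy, and $k=q$.
\end{itemize}
Two nodes are inseparable exactly when they are inseparable in both copies. In each copy, replace every soft node of degree more than $3$ by a soft path, and give all edges weight $1$.

Each copy is an instance. Before the first step, $H$ consists of one soft node adjacent to all heavy nodes, and $\Gamma$ has no plain nodes. The first step deletes the edges of $H$ and creates all plain nodes, which project to the single core. Each later step is one deletion. We have $s,a=O(m)$, $\rho=1$, $F=O(\kappa)$ and $h,N=O(m/k^3)$.

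In the first copy, a \emph{round} applies Lemma~\ref{lem:soften} and then Lemma~\ref{lem:contract}. In the second copy, it applies only Lemma~\ref{lem:contract}, with $b=0$. In both cases there is a constant $c$ such that
\[s_{j+1}\le\ell^{c}s_j,\qquad \rho_{j+1}\le\ell^{c}D\rho_j,\qquad a_{j+1}\le\ell^{c}a_j/D+m\Lambda/q .\]
We perform $L=\lceil2c_0\ell/\log D\rceil=O(\sqrt{\ell/\log\ell})$ rounds and then apply Lemma~\ref{lem:last}. Each construction uses fresh random bits and passes updates only to later constructions, so its input is independent of its own choices.

We verify~\eqref{eq:standing}. Since $\ell^c\le\sqrt D$, we have $\rho_j\le D^{2L}=\log^{O(1)}m$ and $s_j=O(m\ell^{cL})$. The exponent depends only on $c_0$, and not on $C$. Each round multiplies $F$ by $O(\kappa k^4)$, so $\log(\kappa k^4F_j)=O(L\ell)=o(\ell^2)$. Each round adds $\Ot(s_j/k^3)$ to $N$. It adds to $h$ an amount $m\Lambda/k$ that does not depend on $h$. So the exponents in these two bounds do not grow with the number of rounds.

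Solving the recurrences gives
\[\rho_ja_j\le O(m\,\ell^{2cj})+m\Lambda/q\qquad\text{and}\qquad a_L\le O(m/\log^{c_0}m)+m\Lambda/q .\]
For $C$ large enough, the total time is therefore
\[m\cdot D^{O(1)}\cdot\ell^{O(L)}=m\,2^{O(\sqrt{\ell\log\ell})}.\]
A query branches at most three ways in each round, and takes $O(3^L)$ time.
\end{proof}

\section{Conclusion and implications}\label{sec:concl}

\paragraph{Biconnectivity, $2$-edge connectivity and connectivity.}
The three problems differ only in which nodes are hard.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Subdivide every edge of the graph by a new node. If all nodes are hard, two vertices are inseparable exactly when they are biconnected. If only the new nodes are hard, they are inseparable exactly when they are $2$-edge connected. If no node is hard, they are inseparable exactly when they are connected. Apply Theorem~\ref{thm:net} to these three networks, which have size $O(m+n)=O(n^2)$.
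\end{proof}

\paragraph{Vertex deletions and adaptive adversaries.}
The time bound covers the deletion of all edges, so it also covers vertex deletions. The theorem remains true when the deletions depend on earlier answers. The correct answers are determined by the graph, so up to the first error an adversary makes the same deletions as it would against an exact oracle. That sequence is independent of our random choices, and whp we make no error on it.

\paragraph{What remains open.}
We have not reached constant amortized time, which is what Holm and Rotenberg~\cite{HR} asked about. Our overhead comes from the factor $(\log\log n)^{O(1)}$ by which $\rho a$ grows in each round. We also do not know how to obtain sublogarithmic time deterministically.

\end{document}
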